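\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.2cm,a4paper]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{pblm}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand\dist{\operatorname{dist}}
\newcommand\supp{\operatorname{supp}}
\newcommand\M{\mathbb M}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\SH{\mathbb{SH}}
\newcommand\s{\mathbb S}
\newcommand\cC{\mathcal C}
\newcommand\cR{\mathcal R}
\newcommand\ve{\varepsilon}
\newcommand\vt{\vartheta}

\title[Eigenbases with maximal $L^p$ norm growth]{Eigenbases with maximal $L^p$ norm growth on spheres and in every conformal class of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every conformal class on every closed surface contains a smooth metric for which each orthonormal eigenbasis has a subsequence of any prescribed density $D<1$ with maximal $L^p$ norm growth for $2<p\le6$. With a smaller positive density, one subsequence has maximal growth for all $2<p\le\infty$. Thus the problem of Sogge and Zelditch has no topological or conformal obstruction. On the round sphere of any dimension, we construct a single orthonormal basis that has maximal growth for all $p$, with absolute constants. This solves a recent problem of Han.
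\end{abstract}

\maketitle

\section{Introduction}

Let $(\M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$. An \emph{eigenbasis} is an orthonormal basis $\{u_j\}$ of $L^2(\M)$ with $-\Delta_gu_j=\lambda_j^2u_j$ and $\lambda_j$ nondecreasing. Sogge's estimate \cite{So} states that $\|u_j\|_p\lesssim\lambda_j^{\sigma(p)}$, where
$$\sigma(p)=\begin{cases}\frac{n-1}2\left(\frac12-\frac1p\right),&2\le p\le p_n=\frac{2(n+1)}{n-1},\\ n\left(\frac12-\frac1p\right)-\frac12,&p_n\le p\le\infty.\end{cases}$$
Write $\SH_k$ for the spherical harmonics of degree $k$ on $\s^n$. The Gaussian beam $Q_k=c_k(x_1+ix_2)^k$ attains this growth for $p\le p_n$, and the zonal harmonic $Z_k$ attains it for $p\ge p_n$. Both are normalized in $L^2$.

A subsequence $\{u_{j_m}\}$ has \emph{density} $D$ if $\#\{j_m\le N\}/N\to D$. Sogge and Zelditch \cite{SZ2} proved that on a surface whose periodic geodesics have measure zero, every eigenbasis has a subsequence of density one along which $\|u_j\|_p=o(\lambda_j^{\sigma(p)})$ for $2<p<6$. They raised the following problem for $p=4$, and Han \cite[Problem 5]{H1} raised it for $p>6$.

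\begin{pblm}\label{pb}
Which surfaces have an eigenbasis with a subsequence of positive density along which $\|u_j\|_p\gtrsim\lambda_j^{\sigma(p)}$?
\end{pblm}

Han \cite{H1} showed that the round $\s^2$ is an example for $2<p\le6$. For large $k$ he found $\lfloor(2k+1)/400\rfloor$ orthonormal elements of $\SH_k$ with $\|u_i\|_p\ge\frac12\|Q_k\|_p$. As reported there, Bourgain obtained a positive density independently in an unpublished note. The strongest result we know of is Han's recent paper \cite{H2}. It gives one orthonormal basis of $\SH_k$ on $\s^n$ with maximal growth for $2<p\le p_n$, and another for $p\ge p_n$, and it asks whether one basis can serve for all $p$. Our first theorem answers this question, and retains the constant $\frac12$ of \cite{H1} at density one.

\begin{thm}\label{thm:sphere}
For all $n\ge2$ and $k\ge1$ there is an orthonormal basis $\{u_i\}$ of $\SH_k$ such that
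$$\|u_i\|_p\ge\max\left\{\tfrac12\|Q_k\|_p,\ \tfrac14\|Z_k\|_p\right\}\quad\text{for all $i$ and all }2\le p\le\infty.$$
The basis can be taken real-valued if both constants are replaced by $\frac1{20}$.
\end{thm}

All these results select special vectors from the large eigenspaces of a round sphere. One might therefore expect Problem \ref{pb} to have a rigid answer. Our main theorem shows that it does not, and that no selection is needed.

\begin{thm}\label{thm:main}
Let $(\M,g_*)$ be any closed connected surface and $U\subset\M$ a nonempty open set. There are smooth metrics $g$, conformal to $g_*$ and equal to $g_*$ outside $U$, of each of the following kinds.
\begin{enumerate}[(I)]
\item Given $0<D<1$ and $\delta>0$, one can choose $g$ and $c>0$ so that every eigenbasis of $g$ has a subsequence of density $D$ along which
$$\|u_j\|_p\ge c\lambda_j^{\sigma(p)}\quad(2<p\le6),\qquad\|u_j\|_p\ge c\lambda_j^{\sigma(p)-\delta}\quad(6<p\le\infty).$$
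\item One can choose $g$ and $D,c>0$ so that every eigenbasis of $g$ has a subsequence of density $D$ along which
$$\|u_j\|_p\ge c\lambda_j^{\sigma(p)}\quad\text{for all }2<p\le\infty.$$
\end{enumerate}
On $\s^2$ there are also metrics of both kinds that have nonconstant curvature and are arbitrarily $C^\infty$-close to the round metric.
\end{thm}

Together with Sogge's estimate, this determines the order of the average studied in \cite{SZ2}.

\begin{cor}
For these metrics, the mean of $\|u_j\|_4^4$ over $\lambda_j\le\lambda$ is $\approx\lambda^{1/2}$ in every eigenbasis.
\end{cor}

\subsection*{Further remarks and some background}
Smoothness cannot be replaced by analyticity in (II). Indeed, an analytic surface with maximal $L^\infty$ growth is homeomorphic to the sphere or the projective plane \cite{SZ1}.

Theorem \ref{thm:main} does not classify the metrics in Problem \ref{pb}. The density in (II) is small, and we do not know whether the loss $\delta$ in (I) can be removed, or whether density one can occur with nonconstant curvature. We make no claim that the constants in Theorem \ref{thm:sphere} are optimal.

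Studying a perturbation of the sphere through its compressions to the spaces $\SH_k$ goes back to Weinstein \cite{We} and Guillemin \cite{G}. Quasimodes in positive density go back to Colin de Verdi\`ere \cite{CdV}. Verdasco \cite{V1,V2} studies quantum limits for singular perturbations of the sphere supported at points or on an equator. Our perturbation is smooth, and its pieces also concentrate near points close to an equator. The proof of Theorem \ref{thm:sphere} uses the greedy selection of Dvoretzky and Rogers \cite{DR}, which is applied to coherent states in \cite[Proposition 6.1]{H3}, and a pairing of basis vectors as in \cite{H2}.

\subsection*{Organization of the paper}
Section \ref{sec:pre} contains an outline and three preliminary lemmas. We construct the metrics in Section \ref{sec:metric} and prove Theorem \ref{thm:main} in Section \ref{sec:main}. Section \ref{sec:sphere}, which can be read independently, proves Theorem \ref{thm:sphere}.

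\section{Outline of the proof and preliminaries}\label{sec:pre}

\subsection*{Outline of the proof}
We perturb the round metric $g_0$ on $\s^2$ to $(1+V)g_0$, with $V$ supported near the equator. The basic piece of $V$ is a small mirror $T(\theta)w(y)$, where $\theta$ is the longitude and $y$ the latitude. Here $T$ is a flat-topped bump of width about $k^{-1/2}$, and $\widehat w$ is a flat-topped bump at frequency about $k$. On $\SH_k$ the mirror acts as a one-dimensional operator whose energy curves are rectangles with rounded corners. The horizontal sides correspond to Gaussian beams, and the vertical sides to waves focusing at a point. Hence its eigenfunctions are large in both senses.

The difficulty is that $V$ must be smooth, so the mirrors used at low frequencies are far stronger than those used later. We therefore replace each mirror by a function that has almost the same low Fourier coefficients but is supported on tiny discs. Most waves of much higher frequency miss these discs. During the transition, an arc of the equator is out of use, so we use several arcs in rotation. The waves also miss a polar cap, where any surface can be attached.

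\subsection*{Notation}
Until Section \ref{sec:sphere} the dimension is two, and $\delta,\vt\in(0,\frac1{100})$ are fixed. Constants may depend on all fixed parameters, and $k$ is large. An exponent $-\infty$ means that the bound holds with every negative exponent.

A function is \emph{Gevrey} if $|\chi^{(j)}|\le C^{j+1}j!^2$. If it has compact support, then $\widehat\chi(s)=O(e^{-c|s|^{1/2}})$. Fix even real Gevrey functions $\chi_0,\psi$ supported in $[-1,1]$, with $0\le\chi_0\le1$, $\chi_0=1$ near $0$, and $\int\psi=1$. Put $\psi_\rho(y)=\rho^{-1}\psi(y/\rho)$.

On a closed surface we use Weyl's law $\#\{\lambda_j\le\lambda\}\sim\operatorname{Area}(\M)\lambda^2/4\pi$ and the estimate $\|\nabla u_j\|_\infty\lesssim\lambda_j\|u_j\|_\infty$ of \cite{SX}. The latter implies
\begin{equation}\label{eq:bern}
\|u_j\|_p\gtrsim\lambda_j^{-2/p}\|u_j\|_\infty.
\end{equation}

\subsection*{Spherical harmonics near the equator}
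Write $x=(\cos y\cos\theta,\cos y\sin\theta,\sin y)$ and $\Gamma=\{y=0\}$. Put
$$\mu_k=k(k+1),\qquad\kappa=k+\tfrac12,\qquad\eta_m=\sqrt{\kappa^2-m^2}.$$
The standard basis of $\SH_k$ is $Y^k_m=(2\pi\cos y)^{-1/2}\phi_m(y)e^{im\theta}$, with $\phi_m$ real. We say that $m$ has parity $+$ or $-$ according as $k-m$ is even or odd. Then $\phi_m$ is even or odd, and we take $\phi_m(0)>0$ or $\phi_m'(0)>0$, respectively.

\begin{lemma}\label{lem:wkb}
Let $\eta_m\ge\vt k/2$ and $|y|\le k^{-1/2}$. For parity $+$,
$$\phi_m(y)=a_m\left(\cos\eta_my+O(|y|/k+k|y|^3)\right),\qquad a_m=\left(\frac{2\kappa}{\pi\eta_m}\right)^{1/2}(1+O(k^{-2})).$$
For parity $-$ the same holds with $\sin$ in place of $\cos$.
\end{lemma}

\begin{proof}
Let $\gamma_j=4^{-j}\binom{2j}j=(\pi(j+\frac14))^{-1/2}(1+O(j^{-2}))$. The classical values of the Legendre functions at zero give, in the two cases,
$$\phi_m(0)^2=\kappa\gamma_{\frac{k+m}2}\gamma_{\frac{k-m}2},\qquad\phi_m'(0)^2=\kappa(k^2-m^2)\gamma_{\frac{k+m-1}2}\gamma_{\frac{k-m-1}2}.$$
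This determines $a_m$. The equation $\phi_m''+(\kappa^2-(m^2-\frac14)\sec^2y)\phi_m=0$ has the form $\phi_m''+\eta_m^2\phi_m=O(1+k^2y^2)\phi_m$. Duhamel's formula and Gronwall's inequality finish the proof.
\end{proof}

\subsection*{Localization along great circles}
Let $\Pi_k$ be the projection onto $\SH_k$, and let $\cR_k=(-\Delta_{g_0}-\mu_k)^{-1}(1-\Pi_k)$. Let $q_\omega$ be a rotation of $Q_k$ with pole $\omega\in\s^2$, so that it concentrates on the great circle $\omega^\perp$. Then
\begin{gather}
|q_\omega(x)|+k^{-1}|\nabla q_\omega(x)|\lesssim k^{1/4}e^{-ck(x\cdot\omega)^2},\label{eq:q1}\\
\sum_{|m-k\omega_3|\ge s}|\langle q_\omega,Y^k_m\rangle|^2\le2e^{-s^2/k},\label{eq:q2}\\
\Pi_kG=(2k+1)\int\langle G,q_\omega\rangle q_\omega\,d\omega,\label{eq:q3}
\end{gather}
where $d\omega$ is the uniform probability measure. The first bound follows from the formula for $Q_k$. The second is Hoeffding's inequality, since $|\langle q_\omega,Y^k_m\rangle|^2$ is the probability of $k+m$ successes in $2k$ trials with success probability $(1+\omega_3)/2$ \cite[Chapter 15]{Wi}. The third is Schur's lemma.

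For $x_0\in\Gamma$ and an interval $I\subset[0,1-\vt^2/4]$, let $\cC(x_0,I)$ be the union of the great circles $\omega^\perp$ through $x_0$ with $\omega_3\in I$. These circles cross $\Gamma$ at angles bounded below.

\begin{lemma}\label{lem:loc}
Let $r=C_0k^{-\delta}$ with $C_0\ge1$ fixed. For $G\in L^2(\s^2)$ put
$$\mathcal E(G)=\|G\|_{L^2(\dist(x,\{\pm x_0\})>r)}+\max_{l\le2k,\ m\notin kI}|\langle G,Y^l_m\rangle|+e^{-k^{1/4}}\|G\|_2.$$
There is a constant $C$ such that, on $\Omega=\{\dist(x,\cC(x_0,I))\ge Cr\}$,
$$\|\Pi_kG\|_{L^2(\Omega)}+\|\cR_kG\|_{L^2(\Omega)}\lesssim k^C\mathcal E(G).$$
\end{lemma}

\begin{proof}
First let $|l-k|\le k^{1-\delta}$, and apply \eqref{eq:q3} in degree $l$. If $|\omega\cdot x_0|\ge3r$, then $|\langle G,q_\omega\rangle|\lesssim\mathcal E(G)$ by \eqref{eq:q1}. If $\dist(\omega_3,I)\ge3r$, then $|\langle G,q_\omega\rangle|\lesssim k\mathcal E(G)$ by \eqref{eq:q2}. Every other $\omega$ is within $O(r)$ of the pole of a circle in $\cC(x_0,I)$, so $q_\omega=O(e^{-k^{1/4}})$ on $\Omega$ if $C$ is large. This bounds $\Pi_lG$.

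Up to a combination of these $\Pi_l$ with coefficients bounded by one, $\cR_k$ equals $\mathfrak m\big(\sqrt{1/4-\Delta_{g_0}}\big)$, where
$$\mathfrak m(s)=\frac{1-\chi_0(k^{\delta-1}(s-\kappa))-\chi_0(k^{\delta-1}(s+\kappa))}{s^2-\kappa^2}.$$
This function is even, and $\|\mathfrak m^{(j)}\|_1\le C^{j+1}j!^2k^{-(1-\delta)j}$. Hence $\int_{|t|>r}|\widehat{\mathfrak m}(t)|\,dt\lesssim e^{-k^{1/4}}$. As in \cite{CGT}, write the operator as a superposition of the propagators $\cos\big(t\sqrt{1/4-\Delta_{g_0}}\big)$. By finite propagation speed, the part of $G$ within distance $r$ of $\pm x_0$ contributes $O(e^{-k^{1/4}}\|G\|_2)$ on $\Omega$. For the rest of $G$, use $|\mathfrak m|\le1$.
\end{proof}

\subsection*{A one-dimensional model}
Fix $\beta\in C_c^\infty(0,1)$ with $0\le\beta\le1$, such that $\{\beta=1\}$ is an interval of positive length and $\beta'\ne0$ wherever $0<\beta<1$. Fix a nonzero real $\chi_1\in C_c^\infty$ supported in the interior of $\{\beta=1\}$. Let $\Xi$ be a diffeomorphism from an interval containing $0$ onto $[0,1]$, with $|\Xi'|\approx1$ and all derivatives bounded. Put
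$$b=\beta\circ\Xi,\qquad\chi_2=\chi_1\circ\Xi,\qquad P(X,\xi)=\beta(X)b(\xi).$$

\begin{lemma}\label{lem:model}
Let $A$ be compact and self-adjoint on $L^2(\R)$, with $\|A-\mathrm{Op}_h^w(P)\|=O(h^2)$. The following hold as $h\to0$, uniformly in $\Xi$.
\begin{enumerate}[(a)]
\item $A$ has $(2\pi h)^{-1}(\operatorname{Area}\{\vt\le P\le1-\vt\}+o(1))$ eigenvalues in $[\vt,1-\vt]$.
\item Suppose $\|f\|\approx1$ and $\|(A-E)f\|\le h^2$, where $\vt/2\le E\le1-\vt/2$. Then there are $\zeta_0$ and $X_0$, with $h\zeta_0\in\supp b$ and $X_0\in\supp\beta$, such that $|\langle f,f_1\rangle|\gtrsim1$ and $|\langle f,f_2\rangle|\gtrsim1$ for
$$f_1=\chi_1(X)e^{i\zeta_0X},\qquad f_2=h^{-1/2}\check\chi_2\big((X-X_0)/h\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
The symbols $P$ lie in a compact subset of $C_c^\infty(\R^2)$. Part (a) is the semiclassical Weyl law \cite[Chapter 9]{DS}.

For (b), we first claim that $\|\chi_1f\|\gtrsim1$ and $\|\chi_2(hD_X)f\|\gtrsim1$. Otherwise take a sequence of counterexamples along which $P$ and $E$ converge and $f$ has a semiclassical defect measure. This measure is nonzero, because $f=E^{-1}Af+O(h^2)$ is microlocalized in a compact set. It is supported on $\{P=E\}$ and is invariant under the Hamiltonian flow \cite[Chapter 5]{Zw}. The set $\{P=E\}$ is one closed curve without critical points, so the measure charges every arc of it. This curve contains the segments $\{\beta(X)=1,\ b(\xi)=E\}$ and $\{b(\xi)=1,\ \beta(X)=E\}$. This is a contradiction.

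Since $\chi_1P=\chi_1b$ and $\chi_2P=\chi_2\beta$, the symbol calculus gives
$$\|(b(hD_X)-E)\chi_1f\|=O(h),\qquad\|(\beta(X)-E)\chi_2(hD_X)f\|=O(h).$$
Each of $b-E$ and $\beta-E$ has exactly two zeros, both simple. By Chebyshev's inequality, half the $L^2$ mass of $\widehat{\chi_1f}$ lies in two intervals of length $O(1)$, and half that of $\chi_2(hD_X)f$ lies in two intervals of length $O(h)$. So $|\widehat{\chi_1f}(\zeta_0)|\gtrsim1$ and $|\chi_2(hD_X)f(X_0)|\gtrsim h^{-1/2}$ at points of these intervals, as required.
\end{proof}

\section{Construction of the metrics}\label{sec:metric}

\subsection*{Runs, rows and cells}
The two parts of Theorem \ref{thm:main} use the following parameters, where $H$ is an integer.
\begin{itemize}
\item Case I: $R_i=i^{1/\delta}$, $L=10/\delta$, $H$ is large, and $a=H-1$.
\item Case II: $R_i=2^i$, $L=1+\delta$, $H$ satisfies $L^{H-1}\ge10/\delta$, and $a=1$.
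\end{itemize}
In both cases $L^{H-a}\ge10/\delta$. Put
$$d_i=R_{i+1}-R_i,\qquad\ell_i=R_i^{-1/2},\qquad t_\nu=t_0^{L^\nu},\qquad B=(8L^a+20)/\delta.$$
Then $R_i^{1-\delta}\le d_i\lesssim R_i$. The large number $t_0$ is chosen after all other parameters.

Divide $\R/\pi\Z$ into $H$ equal arcs, viewed as antipodally symmetric subsets of $\Gamma$. The \emph{run} $\nu\ge0$ uses the arc numbered $\nu\bmod H$ and the \emph{rows} $i$ with $t_\nu\le R_i<t_{\nu+a}$. A \emph{cell} $\alpha$ consists of a run $\nu$, one of its rows $i$, and an interval $[\theta_\alpha,\theta_\alpha+\ell_i]$ in its arc with $\theta_\alpha\in\ell_i\Z$.

Let $T_\alpha$ be the $\pi$-periodization of $\beta((\theta-\theta_\alpha)/\ell_i)$. Define an even real function $w_i^0$, and its truncation $w_i$, by
$$\widehat{w_i^0}(2\eta)=\frac{\pi\eta}{R_i}\,\beta\left(\frac{\eta-R_i}{d_i}\right)\quad(\eta\ge0),\qquad w_i(y)=w_i^0(y)\chi_0(R_i^{1-2\delta}y).$$
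Since $|w_i^0(y)|\lesssim d_i(1+d_i|y|)^{-\infty}$, we have
\begin{equation}\label{eq:w}
\|w_i\|_1\lesssim1,\qquad\supp w_i\subset\{|y|\le R_i^{-1+2\delta}\},\qquad\widehat{w_i}=\widehat{w_i^0}+O(R_i^{-\infty}).
\end{equation}
The mirror of the cell is $F_\alpha=T_\alpha(\theta)w_i(y)$.

\subsection*{Replacing the mirrors}
Let $N_\nu$ be the least even integer with $N_\nu\ge t_{\nu+a}^2$, and let $\rho_\nu=N_\nu^{-3}$. We regard functions supported near $\Gamma$ also as functions on the torus $(\theta,y)\in(\R/2\pi\Z)^2$.

\begin{lemma}\label{lem:rep}
For each cell $\alpha$ of run $\nu$ and row $i$ there is a smooth real function $V_\alpha$ with these properties.
\begin{enumerate}[(a)]
\item The Fourier coefficients of $V_\alpha-F_\alpha$ with both indices at most $t_{\nu+a}^{1+\delta/2}$ in absolute value are $O(t_\nu^{-\infty})$.
\item $\|V_\alpha\|_{C^s}\lesssim_s\exp(t_\nu^{5\delta})$ for all $s$. In Case I, also $\|V_\alpha\|_\infty\lesssim R_iN_\nu^4$.
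\item $V_\alpha$ is supported in $\{\theta\in\supp T_\alpha,\ |y|\le R_i^{-1/2}\}$. Its support also lies in a union of discs of radius $2\rho_\nu$ depending only on $\nu$. There are $O(N_\nu^2)$ discs in Case I. In Case II there are $O(N_\nu)$ discs, all centered on $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $t,N,\rho$ for $t_\nu,N_\nu,\rho_\nu$, and put
$$\Psi(\theta)=\frac{2\pi}N\sum_{j\in\Z}\psi_\rho(\theta-2\pi j/N).$$
This function has mean one and is $O(N^2)$. Its Fourier coefficients are bounded and supported on $N\Z$. Derivatives of $F_\alpha$ of order $s$ are $O(R_i^{s+1})$, and $R_i\le N^{1/2}$. Hence the Fourier coefficients of $F_\alpha$, or of $T_\alpha$, beyond $N/2$ have total size $O(t^{-\infty})$. In Case I it therefore suffices to take $V_\alpha=F_\alpha\Psi(\theta)\Psi(y)$.

In Case II we have $t_{\nu+a}^{1+\delta/2}\le t^{1+2\delta}$. By \eqref{eq:w}, the function $\widehat{w_i}(s)/\widehat\psi(\rho s)$ is holomorphic and $O(\exp(4t^{4\delta}))$ on the disc $|s|\le4t^{1+2\delta}$. Let $\mathcal P$ be its Taylor polynomial at $0$ of order $\lceil4t^{4\delta}\rceil$, and put $w^\sharp=\mathcal P(D_y)\psi_\rho$. This is a real function supported in $[-\rho,\rho]$. Cauchy's estimates give
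$$|\widehat{w^\sharp}(s)-\widehat{w_i}(s)|\lesssim e^{4t^{4\delta}}4^{-4t^{4\delta}}=O(t^{-\infty})\quad\text{for real }|s|\le t^{1+2\delta}.$$
With the Gevrey bounds for $\psi$, they also give $\|w^\sharp\|_{C^s}\lesssim_s\exp(Ct^{4\delta}\log t)$. Take $V_\alpha=T_\alpha(\theta)\Psi(\theta)w^\sharp(y)$.
\end{proof}

\subsection*{The metric}
Let $\tau_\alpha\in[1,2]$ be numbers to be chosen in Section \ref{sec:main}. Set
$$\ve_\nu=\exp(-t_\nu^{10\delta}),\qquad V_\nu=\ve_\nu\sum_{\alpha\text{ in run }\nu}\tau_\alpha R_i^BV_\alpha,\qquad V=\sum_\nu V_\nu,$$
where $i$ is the row of $\alpha$. A run has polynomially many cells in terms of $t_\nu$. So for large $t_0$,
\begin{equation}\label{eq:V}
\|V_\nu\|_{C^s}\lesssim_s\ve_\nu\exp(2t_\nu^{5\delta}),\qquad\sum_{\nu'>\nu}\|V_{\nu'}\|_\infty\le\ve_\nu^2.
\end{equation}
Thus $V$ is smooth, and $V\to0$ in $C^\infty$ as $t_0\to\infty$.

Let $\mathcal D$ be the cap of radius $\vt$ about the north pole. We shall prove the conclusions of Theorem \ref{thm:main} for every closed surface $(\M,g)$ satisfying
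\begin{equation}\label{eq:M}
(\s^2\setminus\mathcal D,(1+V)g_0)\text{ embeds isometrically in }(\M,g),\qquad\operatorname{Area}(\M)\le4\pi(1+\vt).
\end{equation}

This is enough. Given $g_*$ and $U$, take an isothermal coordinate $|z|<2$ inside $U$. On $|z|<1$ the metric $4r^2|dz|^2/(r^2+|z|^2)^2$ is the unit sphere minus a cap of radius $2\arctan r$. Join it to $r^2g_*$ by a partition of unity in $1<|z|<\frac32$. The result is conformal to $g_*$, and the complement of $\{|z|<1\}$ has area $O(r^2)$. For small $r$, multiplication by $1+V$ gives \eqref{eq:M}. Finally multiply the metric by $r^{-2}$, which changes only the constant $c$ in the theorem.

\subsection*{The operator of a cell}
A cell $\alpha$ of run $\nu$ and row $i$ is \emph{admissible} for the degree $k$ if $[R_i,R_{i+1}]\subset[\vt k,(1-\vt)k]$. Then
\begin{equation}\label{eq:kt}
t_\nu\le k\le t_{\nu+a}/\vt=t_\nu^{L^a}/\vt.
\end{equation}
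Define
$$I_\alpha=\{m/k:m>0\text{ real},\ R_i\le\eta_m\le R_{i+1}\}\subset[\sqrt\vt,1-\vt^2/4].$$
Let $x_\alpha\in\Gamma$ have longitude $\theta_\alpha$, and let $\cC_\alpha=\cC(x_\alpha,I_\alpha)$. This set has distance at least $\sqrt\vt\ge10\vt$ from the north pole.

We drop the index $i$ from $R_i,d_i,\ell_i$. On the \emph{rectangle} $[\theta_\alpha,\theta_\alpha+\ell]\times kI_\alpha$ in the $(\theta,m)$-plane, put
$$X=\frac{\theta-\theta_\alpha}\ell,\quad\xi=\frac{m-m_\alpha}d,\quad\Xi(\xi)=\frac{\eta_m-R}d,\quad h=\frac1{\ell d},$$
where $m_\alpha=\sqrt{\kappa^2-R^2}$. Then $\Xi$ is as in Lemma \ref{lem:model}, and $k^{-1/2}\lesssim h\lesssim k^{-1/2+\delta}$.

Fix a real Gevrey $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le1$ and $\chi=1$ near $\supp\beta$. Write $\eta=R+d\,\Xi(\xi)$, $\eta'=R+d\,\Xi(\xi')$ and $\bar\eta=(\eta+\eta')/2$. Define $A=A_{\alpha,k}$ on $L^2(\R)$ by
\begin{gather*}
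\widehat{Af}(\zeta)=\frac1{2\pi}\int\widehat\beta(\zeta-\zeta')\,\mathcal B(h\zeta,h\zeta')\,\widehat f(\zeta')\,d\zeta',\\
\mathcal B(\xi,\xi')=\chi(\Xi(\xi))\,\chi(\Xi(\xi'))\,\frac{\bar\eta}{\sqrt{\eta\eta'}}\,\beta\left(\frac{\bar\eta-R}d\right).
\end{gather*}
The function $\mathcal B$ is symmetric, is bounded in $C_c^\infty$, and equals $b$ on the diagonal. So $\mathcal B(\xi,\xi')=b(\frac{\xi+\xi'}2)+O(|\xi-\xi'|^2)$. By Schur's test, $A$ satisfies the hypothesis of Lemma \ref{lem:model}. Note that $A$ does not depend on the numbers $\tau_\alpha$.

An admissible cell $\alpha$ of run $\nu$ is \emph{free} if $\cC_\alpha$ has distance at least $k^{-\delta/2}$ from $\supp V_{\alpha'}$ for every cell $\alpha'$ of every earlier run.

\begin{lemma}\label{lem:free}
There is $D_1>0$ such that, for all large $k$, the operators $A_{\alpha,k}$ of the free cells have together at least $D_1k/2$ eigenvalues in $[\vt,1-\vt]$. In Case I, $D_1$ can be made arbitrarily close to $1$, with $\vt$ arbitrarily small, by the choice of $\beta,\vt,H,t_0$.
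\end{lemma}

\begin{proof}
The admissible rectangles are essentially disjoint subsets of $(\R/\pi\Z)\times[0,k]$, which has area $\pi k$. By Lemma \ref{lem:model}(a), a cell contributes $(1+o(1))/2\pi$ times the area of the part of its rectangle where $\vt\le P\le1-\vt$.

In Case I, each admissible row belongs to $H-1$ runs, on different arcs. The rectangles thus cover a proportion at least $(1-1/H)(1-2\sqrt\vt)-o(1)$ of the total area. Also $\Xi$ is affine up to $o(1)$. Choose $\beta$ so that $\{0<\beta<1\}$ has measure close to $1$, and then choose $\vt$ small. Then $\{\vt\le P\le1-\vt\}$ fills nearly all of each rectangle. In Case II there is always an admissible row, and these sets cover a proportion bounded below independently of $t_0$.

It remains to show that the rectangles of cells that are not free cover a proportion $O(1/t_0)+o(1)$. Let $\alpha$ belong to run $\nu$. A run $\nu'$ with $\nu-H<\nu'<\nu$ is supported within $t_{\nu'}^{-1/2}$ of a different arc. By transversality it affects only cells within distance $o(1)$ of the ends of the arc of $\alpha$.

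For $\nu'\le\nu-H$ we have $N_{\nu'}\lesssim t_\nu^{2/L^{H-a}}\le k^{\delta/5}$. Suppose that $\cC_\alpha$ comes within $k^{-\delta/2}$ of a given disc of run $\nu'$, and put $r=\rho_{\nu'}+k^{-\delta/2}$.

In Case II the center of the disc is on $\Gamma$, so $\theta_\alpha$ is within $O(r)$ of its longitude modulo $\pi$. In Case I the rectangle has diameter $O(k^{-\delta})$ in the variables $(\theta,\omega_3)=(\theta,m/k)$. For each of its points, one of the two corresponding great circles therefore passes within $O(r)$ of the center. Since $d\theta\,d\omega_3$ is the invariant measure on great circles, such points form a set of measure $O(r)$. In both cases one disc excludes a proportion $O(r)$. The total is at most a constant times
$$\sum_{\nu'\le\nu-H}N_{\nu'}^2\big(N_{\nu'}^{-3}+k^{-\delta/2}\big)\lesssim t_0^{-1}+k^{-\delta/10}.$$
Only $O(1)$ runs $\nu$ have admissible cells for a given $k$, so the lemma follows.
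\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection*{Quasimodes attached to a cell}
Fix a large $k$, a free cell $\alpha$ of run $\nu$ and row $i$, and a parity $\pm$. For $f\in L^2(\R)$ with $\|f\|\lesssim1$, put $\tilde f=(\chi\circ\Xi)(hD_X)(\chi f)$. For $m$ of the chosen parity, put
$$c_m=(\ell/\pi)^{1/2}\,\widehat{\tilde f}\big(\ell(m-m_\alpha)\big)\,e^{-im\theta_\alpha}.$$
These coefficients vanish unless $m$ lies in $kI_\alpha$ at distance $\gtrsim d$ from its ends. Define
$$Sf=\sum_mc_m\left(\frac{\eta_m}{4\kappa}\right)^{1/2}e^{im\theta}\times\begin{cases}\psi_{k^{-2}}(y)&\text{for parity }+,\\-\eta_m^{-1}\psi'_{k^{-2}}(y)&\text{for parity }-,\end{cases}\qquad Jf=\Pi_kSf.$$
Lemma \ref{lem:wkb} and Parseval's identity give
\begin{equation}\label{eq:J}
Jf=\sum_mc_m(1+O(k^{-2}))Y_m^k,\qquad\sum_m|c_m|^2=\|\tilde f\|^2+O(k^{-\infty}).
\end{equation}
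The cutoffs equal one near $\supp P$. Hence $A\tilde f$ and $\widetilde{Af}$ both equal $Af+O(k^{-\infty})$. In particular, $J$ preserves norms up to a factor $1+o(1)$ on the span of the eigenfunctions of $A$ with eigenvalues at least $\vt$.

By Poisson summation, $Sf$ is $\psi_{k^{-2}}(y)$ or $k^{-1}\psi'_{k^{-2}}(y)$ times a function of $\theta$. That function is a sum, with unimodular factors, of the translates by $\pi\Z$ of
\begin{equation}\label{eq:poisson}
\ell^{-1/2}e^{im_\alpha\theta}\,\big(\mathfrak a(hD_X)\chi f\big)\big((\theta-\theta_\alpha)/\ell\big).
\end{equation}
Here $\mathfrak a$ is $\chi\circ\Xi$ times an analytic factor, and is uniformly Gevrey. So $Sf=O(\exp(-ck^{1/2-\delta}))$ at distance more than $k^{-\delta}$ from $\pm x_\alpha$. Lemma \ref{lem:loc} yields
\begin{equation}\label{eq:small}
Jf,\ \cR_kSf=O(e^{-k^{1/5}})\quad\text{in $L^2$ outside the $Ck^{-\delta}$-neighborhood of }\cC_\alpha.
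\end{equation}

Let $F'=\sum\tau_{\alpha'}R_{i'}^BF_{\alpha'}$, summed over the cells $\alpha'$ of run $\nu$ whose row $i'$ satisfies $R_{i'}\ge k^{1-\delta}$.

\begin{lemma}\label{lem:matrix}
We have $\langle F'Jf,Y^l_m\rangle=O(k^{-\infty})$ for $l\le2k$ and $m\notin kI_\alpha$. Moreover,
$$\Pi_k(F'Jf)=\pm\tau_\alpha\kappa R^{B-1}\big(JAf+O_{L^2}(k^{-7/4})\big).$$
\end{lemma}

\begin{proof}
Row $i'$ contributes $R_{i'}^BT(\theta)w_{i'}(y)$ to $F'$, where $T=\sum\tau_{\alpha'}T_{\alpha'}$ is $\pi$-periodic and $|T|\le2$.

For $l\le2k$, the function $Y^k_{m'}\overline{Y^l_m}\cos y$ is a trigonometric polynomial in $y$ of degree at most $3k+1$. By \eqref{eq:w}, the rows with $R_{i'}>2k$ therefore contribute $O(k^{-\infty})$ to both assertions. For the other rows, the Fourier coefficients $\widehat T(m)$ with $|m|>k^{3/4}$ have total size $O(k^{-\infty})$. Since $d\gtrsim k^{1-\delta}$, the first assertion follows. For the second, we need only the indices $m,m'\in kI_\alpha$ of the chosen parity.

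On these indices, the matrix of $Tw_{i'}$ is
$$\int w_{i'}(y)\,\Phi(y)\,\big(\widehat T(m-m')\big)\,\Phi(y)\,dy,\qquad\Phi(y)=\operatorname{diag}(\phi_m(y)).$$
The middle matrix has norm at most $2$, and $|y|\le k^{-1+3\delta}$ on $\supp w_{i'}$. So replacing $\phi_m$ by its main term in Lemma \ref{lem:wkb} costs $O(k^{-2+9\delta})$ in operator norm. There are $O(k^\delta)$ such rows, each with $R_{i'}^B\lesssim R^B$, so these errors are acceptable. With $\eta=\eta_m$ and $\eta'=\eta_{m'}$, the new matrix has entries
$$\widehat T(m-m')\,\frac\kappa{\pi\sqrt{\eta\eta'}}\,\big(\widehat{w_{i'}}(\eta-\eta')\pm\widehat{w_{i'}}(\eta+\eta')\big).$$
Up to $O(k^{-\infty})$ we may assume that $c_{m'}\ne0$ and $|m-m'|\le k^{3/4}$. By \eqref{eq:w}, the first term is then negligible, and so is the second unless $i'=i$. For $i'=i$ the entry is $\pm(\kappa/R)\widehat T(m-m')\mathcal B(\xi,\xi')$, up to a negligible error.

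Write $\mathcal B$ as a Fourier integral. This expresses $A$ as a superposition of the operators $e^{ishD_X}\beta(X)e^{is'hD_X}$, with a rapidly decreasing weight in $(s,s')$. The matrix $\widehat T(m-m')\mathcal B(\xi,\xi')$ is the same superposition on the circle, with $T$ in place of $\beta$. Only $|s|,|s'|\le h^{-1/2}$ matter, and these give translations by $o(1)$ in $X$. Also $\tilde f$ is negligible outside a fixed compact subset of $(0,1)$. Thus only the term $\tau_\alpha T_\alpha$ of $T$ acts, and the result is the coefficient sequence of $\tau_\alpha Af$, up to $O(k^{-\infty})$. Now use \eqref{eq:J}.
\end{proof}

Let $(\M,g)$ satisfy \eqref{eq:M}. We transfer functions from $\s^2$ to $\M$ by multiplying by a fixed cutoff, which vanishes near $\mathcal D$ and equals one outside the concentric cap of radius $2\vt$. Since $\alpha$ is free, \eqref{eq:V} and \eqref{eq:small} give $VJf=O(k^{-\infty})$. So the transfer changes inner products among the functions $Jf$ and their conjugates by $O(k^{-\infty})$. Put
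$$\Lambda_\alpha=\mu_k\ve_\nu\tau_\alpha\kappa R^{B-1}.$$
By \eqref{eq:kt}, $\Lambda_\alpha=O(k^{-\infty})$.

\begin{prop}\label{prop:quasi}
There are $u,z\in C^\infty(\M)$ such that, with errors in $L^2(\M)$,
\begin{align}
(-\Delta_g-\mu_k)u&=\mp\Lambda_\alpha\big(JAf+O(k^{-7/4})\big),&u&=Jf+O(k^{-10}),\label{eq:u}\\
(-\Delta_g-\mu_k)z&=Sf-Jf+O(k^{-10}),&z&=O(k^C).\label{eq:z}
\end{align}
\end{prop}

\begin{proof}
Split $V_\nu=V'+V''$, where $V'$ contains the rows with $R_{i'}\ge k^{1-\delta}$. In Case II, $V''=0$ by \eqref{eq:kt}. In Case I, Lemma \ref{lem:rep}(b) and the choice of $B$ give
$$\|V''\|_\infty\lesssim\ve_\nu k^{(1-\delta)B+2+8L^a}=\ve_\nu k^{B-18}.$$

Put $G=\ve_\nu^{-1}V'Jf$, so that $\|G\|_2\lesssim\exp(3t_\nu^{5\delta})$. We check that $\mathcal E(G)=O(k^{-\infty})$ in Lemma \ref{lem:loc}. The function $V'$ is supported in the strip $|y|\le k^{-1/4}$. This strip meets the neighborhood in \eqref{eq:small} only within $O(k^{-\delta})$ of $\pm x_\alpha$. This handles the first term of $\mathcal E(G)$, since $t_\nu^{5\delta}\le k^{1/20}$. Next, for $l\le2k$ the function $Y^k_{m'}\overline{Y^l_m}\cos y$ has degree at most $3k+1$ in both variables. Lemma \ref{lem:rep}(a) and \eqref{eq:kt} thus give
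\begin{equation}\label{eq:GF}
\langle G,Y^l_m\rangle=\langle F'Jf,Y^l_m\rangle+O(k^{-\infty}).
\end{equation}
So Lemma \ref{lem:matrix} handles the second term. Consequently $\Pi_kG$ and $\cR_kG$ are $O(k^{-\infty})$ on the supports of the earlier runs and on the polar cap of radius $3\vt$.

On $\s^2$ take $u=Jf+\mu_k\ve_\nu\cR_kG$. Then
$$(-\Delta_{g_0}-\mu_k(1+V))u=-\mu_k\ve_\nu\Pi_kG-\mu_k\Big(V''Jf+V_\nu(u-Jf)+\sum_{\nu'>\nu}V_{\nu'}u+\sum_{\nu'<\nu}V_{\nu'}u\Big).$$
The first term in the bracket is $O(\ve_\nu k^{B-18})$. The second and third are $O(\ve_\nu k^{-\infty})$ by \eqref{eq:V}. The fourth is $O(e^{-k^{1/5}}+\ve_\nu k^{-\infty})$, and this is $O(\ve_\nu k^{-\infty})$ because $\ve_\nu\ge\exp(-k^{1/10})$. By \eqref{eq:GF} and Lemma \ref{lem:matrix}, the right side is $\mp\Lambda_\alpha(JAf+O(k^{-7/4}))$.

Now divide by $1+V$, using $\Delta_g=(1+V)^{-1}\Delta_{g_0}$ and $VJAf=O(k^{-\infty})$. On the cap of radius $3\vt$, both $u$ and $\Delta_{g_0}u$ are $O(\ve_\nu k^{-\infty})$. By interior elliptic estimates, the cutoff introduces only an error of that size. This proves \eqref{eq:u}.

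For \eqref{eq:z} take $z=\cR_kSf$, so that $(-\Delta_{g_0}-\mu_k)z=Sf-Jf$. The functions $Vz$, $VSf$ and $VJf$ are $O(k^{-\infty})$ by \eqref{eq:V} and \eqref{eq:small}. The cutoff is handled as before.
\end{proof}

\subsection*{$L^p$ norms of the true eigenfunctions}
For $\varphi\in L^2(\M)$ define $J^*\varphi\in L^2(\R)$ by $\langle J^*\varphi,f\rangle=\langle\varphi,Jf\rangle_{L^2(\M)}$.

\begin{lemma}\label{lem:Lp}
Let $\varphi$ be a normalized eigenfunction of $-\Delta_g$ with eigenvalue $\mu_k\mp\Lambda_\alpha E$, where $\vt/2\le E\le1-\vt/2$. If $\|J^*\varphi\|\gtrsim1$, then, uniformly in $p$,
$$\|\varphi\|_p\gtrsim k^{\frac14-\frac1{2p}}\quad\text{and}\quad\|\varphi\|_p\gtrsim d^{1/2}k^{-2/p},\qquad2\le p\le\infty.$$
\end{lemma}

\begin{proof}
Pairing \eqref{eq:u} with $\varphi$ gives $\langle J(A-E)f,\varphi\rangle=O(k^{-7/4})$ for all unit $f$. Hence $\|(A-E)J^*\varphi\|\le h^2$. Lemma \ref{lem:model}(b) provides $f_1,f_2$ with
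$$|\langle\varphi,Jf_1\rangle|\gtrsim1,\qquad|\langle\varphi,Jf_2\rangle|\gtrsim1.$$

Put $m_1=m_\alpha+\zeta_0/\ell\in kI_\alpha$, and recall that $\ell\approx k^{-1/2}$. The coefficients of $f_1$ satisfy $|c_m|\lesssim k^{-1/4}(1+k^{-1/2}|m-m_1|)^{-\infty}$. By \eqref{eq:q2} and the Cauchy--Schwarz inequality,
$$|\langle Jf_1,q_\omega\rangle|\lesssim(1+\sqrt k\,|\omega_3-m_1/k|)^{-\infty}.$$
For $f_1$, the function \eqref{eq:poisson} is $O\big(k^{1/4}(1+\sqrt k\,|\theta-\theta_\alpha|)^{-\infty}\big)$. So \eqref{eq:q1}, with an integration by parts in $y$ for parity $-$, gives
$$|\langle Jf_1,q_\omega\rangle|=|\langle Sf_1,q_\omega\rangle|\lesssim(1+\sqrt k\,|\omega\cdot x_\alpha|)^{-\infty}.$$
The circles $\{\omega_3=m_1/k\}$ and $\{\omega\cdot x_\alpha=0\}$ are uniformly transversal. Hence $\int|\langle Jf_1,q_\omega\rangle|\,d\omega\lesssim1/k$. By \eqref{eq:q3}, $\|Jf_1\|_1\lesssim\|Q_k\|_1\lesssim k^{-1/4}$. Interpolation with $\|Jf_1\|_2\lesssim1$ gives $\|Jf_1\|_{p'}\lesssim k^{-\frac14+\frac1{2p}}$. The first bound follows from H\"older's inequality.

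Next pair \eqref{eq:z}, for $f=f_2$, with $\varphi$. Since $\Lambda_\alpha=O(k^{-\infty})$, we get $|\langle\varphi,Sf_2\rangle|\gtrsim1$. For $f_2$, the function \eqref{eq:poisson} has $L^1$ norm $O(\ell^{1/2}\|f_2\|_1)=O((\ell h)^{1/2})=O(d^{-1/2})$. Therefore
$$1\lesssim d^{-1/2}\big(\|\varphi\|_\infty+k^{-1}\|\nabla\varphi\|_\infty\big)\lesssim d^{-1/2}\|\varphi\|_\infty.$$
The second bound follows from \eqref{eq:bern}.
\end{proof}

We have $d\gtrsim k^{1-\delta}$ in Case I and $d\approx k$ in Case II. So Lemma \ref{lem:Lp} gives the bounds in Theorem \ref{thm:main}, and it remains to count the eigenfunctions to which it applies.

\subsection*{Counting}
For each free cell choose orthonormal eigenfunctions $e$ of $A_{\alpha,k}$ spanning its spectral subspace for $[\vt,1-\vt]$. A \emph{level} of degree $k$ consists of a free cell $\alpha$, a parity $\pm$, and one such $e$, with eigenvalue $E$. There are at least $D_1k$ levels by Lemma \ref{lem:free}, and at most $O(k)$. The \emph{window} of a level is
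$$\{\mu_k\mp\Lambda_\alpha E':|E'-E|\le k^{-3/2}\}.$$
Windows of different degrees or parities are disjoint. A level is \emph{isolated} if its window meets no window of a different cell.

Choose the $\tau_\alpha$ independently and uniformly in $[1,2]$. Given two levels in different cells, their windows meet only if $\tau_\alpha/\tau_{\alpha'}$ is within a factor $1+O(k^{-3/2})$ of a given number. This has probability $O(k^{-3/2})$. So the number $n_k$ of levels of degree $k$ that are not isolated has expectation $O(k^{1/2})$. Fix a choice for which $\sum_kk^{-7/4}n_k<\infty$. Then $\sum_{k\le K}n_k=O(K^{7/4})$.

Let $\{u_j\}$ be any eigenbasis of $(\M,g)$. Apply \eqref{eq:u} with $f=e$. The resulting $u$ has norm $1+o(1)$ and satisfies
$$\|(-\Delta_g-\mu_k\pm\Lambda_\alpha E)u\|_2\lesssim\Lambda_\alpha k^{-7/4}.$$
By the spectral theorem, applied to $u$ and to $\bar u$,
\begin{equation}\label{eq:mass}
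\sum_{\lambda_j^2\text{ in the window}}\big(|\langle u_j,Je\rangle|^2+|\langle\bar u_j,Je\rangle|^2\big)=2-o(1).
\end{equation}

Let $W_j$ be the sum of $|\langle u_j,Je\rangle|^2+|\langle\bar u_j,Je\rangle|^2$ over the isolated levels whose window contains $\lambda_j^2$. All these levels have the same degree, cell and parity. The functions $Je$ have positive frequencies in $\theta$, and their conjugates have negative frequencies. Since $J$ is almost isometric on the span of the $e$, Bessel's inequality gives $W_j\le1+o(1)$. Also
$$W_j\le\|J^*u_j\|^2+\|J^*\bar u_j\|^2.$$
So if $W_j\ge c_0$ for a fixed $c_0>0$, then Lemma \ref{lem:Lp} applies to $u_j$ or to $\bar u_j$.

Fix $\ve>0$, and consider the $j$ with $K\le\lambda_j\le(1+\ve)K$ as $K\to\infty$. Put $M=((1+\ve)^2-1)K^2$. Summing \eqref{eq:mass} over the isolated levels gives $\sum W_j\ge(D_1-o(1))M$. By Weyl's law and \eqref{eq:M}, there are at most $(1+\vt+o(1))M$ such indices. Thus the proportion of them with $W_j\ge c_0$ is at least
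$$\frac{D_1}{1+\vt}-c_0-o(1).$$
For small $c_0$, this exceeds a fixed $D>0$ in Case II. In Case I it can be made to exceed any prescribed $D<1$. The estimate holds for every $\ve>0$. We may therefore let $\ve\to0$ slowly with $K$ and discard indices, to obtain a subsequence of density exactly $D$. This proves (I) and (II).

Finally, $(\s^2,(1+V)g_0)$ satisfies \eqref{eq:M} and is $C^\infty$-close to the round sphere. By \eqref{eq:mass} it has eigenvalues not of the form $k(k+1)$, so $V\not\equiv0$. If its curvature were constant, $\log(1+V)$ would solve an analytic elliptic equation and would be analytic. This is impossible, since $V$ vanishes near the poles. \qed

\section{Proof of Theorem \ref{thm:sphere}}\label{sec:sphere}

Now $n\ge2$ is arbitrary and $N=\dim\SH_k\ge3$. If $f$ is a rotation of $Q_k$ or $Z_k$, then
\begin{equation}\label{eq:dual}
\|u\|_p\ge|\langle u,f\rangle|\,\|f\|_p\quad\text{for all }u\in\SH_k,\ 2\le p\le\infty.
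\end{equation}
Indeed, up to scalars, $Q_k$ is the only element of $\SH_k$ of weight $k$ under rotations of the $(x_1,x_2)$-plane, and $Z_k$ is the only one invariant under rotations about its pole. The projection of $|f|^{p-2}f$ onto $\SH_k$ has the same symmetry as $f$, so it equals $\|f\|_p^pf$. H\"older's inequality gives \eqref{eq:dual} for finite $p$, and $p=\infty$ follows by a limit. It thus suffices to find a basis in which each vector has inner product of modulus at least $\frac12$ with a rotation of $Q_k$, and at least $\frac14$ with a rotation of $Z_k$.

\begin{lemma}\label{lem:greedy}
Let $W\subset\SH_k$ have dimension $d$, and let $f\in\SH_k$ be a unit vector. There are an orthonormal basis $e_1,\dots,e_d$ of $W$ and rotations $f_1,\dots,f_d$ of $f$ such that
$$|\langle e_i,f_i\rangle|^2\ge\frac{d-i+1}N,\qquad\langle e_j,f_i\rangle=0\quad(j>i).$$
\end{lemma}

\begin{proof}
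Let $W_i$ be the orthogonal complement of $e_1,\dots,e_{i-1}$ in $W$. By Schur's lemma, the projection of a random rotation of $f$ onto $W_i$ has mean square norm $\dim W_i/N$. Choose $f_i$ attaining at least this mean, and let $e_i$ be its normalized projection.
\end{proof}

Put $m=\lfloor N/2\rfloor$. Apply the lemma to $\SH_k$ and $Q_k$, and keep the first $m$ vectors $e_i$ and rotations $q_i$. Then $|\langle e_1,q_1\rangle|=1$ and $|\langle e_i,q_i\rangle|^2\ge\frac12$. The orthogonal complement $W$ of $e_1,\dots,e_m$ is orthogonal to all these $q_i$, and has dimension $d=N-m\ge N/2$.

Apply the lemma to $W$ and $Z_k$, obtaining vectors $w_i$ and rotations $z_i$. For $i\le\lceil d/2\rceil$ we have $|\langle w_i,z_i\rangle|^2\ge\frac14$. For $i\le\lfloor d/2\rfloor$, replace $w_i,w_{d+1-i}$ by $(w_i\pm w_{d+1-i})/\sqrt2$. This gives an orthonormal basis of $W$ in which each vector $w$ satisfies $|\langle w,z\rangle|^2\ge\frac18$ for some rotation $z$ of $Z_k$.

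If $N$ is even, match these vectors $w$ with the $e_i$, and form
$$\frac{e_i\pm\omega w}{\sqrt2},\qquad|\omega|=1.$$
Choose $\omega$ so that $\omega\langle w,z\rangle$ and $\langle e_i,z\rangle$ are perpendicular in the complex plane. Both new vectors then have inner product of modulus at least $\frac12$ with $q_i$ and at least $\frac14$ with $z$.

If $N$ is odd, do the same with $e_2,\dots,e_m$ and the $m-1$ vectors $w$ that do not come from the pair $w_1,w_d$. Complete the basis with
$$\frac{e_1+\omega\zeta^jw_1+\zeta^{2j}w_d}{\sqrt3},\qquad\zeta=e^{2\pi i/3},\quad j=0,1,2.$$
Their inner products with $q_1$ have modulus $1/\sqrt3$. Choose the unimodular $\omega$ so that $\omega\langle w_1,z_1\rangle$ and $\langle e_1,z_1\rangle$ have the same argument. We have $\langle w_d,z_1\rangle=0$, and $|s+\zeta^jt|\ge\frac{\sqrt3}2t$ for $s,t\ge0$. So their inner products with $z_1$ have modulus at least $\frac12|\langle w_1,z_1\rangle|\ge\frac1{2\sqrt2}$. This proves the first assertion.

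For a real basis, make the same selections in the real space, with $\sqrt2\operatorname{Re}Q_k$ in place of $Q_k$. This splits the space into orthogonal blocks of dimension $2$ or $3$. On each block, a rotation of $\sqrt2\operatorname{Re}Q_k$ has projection of norm at least $1/\sqrt2$, and a rotation of $Z_k$ has projection of norm at least $1/\sqrt8$.

In these dimensions, a random unit vector has inner product of modulus less than $t$ with a given unit vector with probability at most $t$. Take $t=\frac17$. A union bound over at most six events gives an orthonormal basis of the block in which every vector captures at least $\frac17$ of the norm of both projections. Each vector then has inner product of modulus at least $\frac1{14}$ with a rotation of $Q_k$, and at least $\frac1{7\sqrt8}>\frac1{20}$ with a rotation of $Z_k$. Now apply \eqref{eq:dual}. \qed

\end{document}
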